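\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cB{\mathcal B}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\bu{\mathbf u}
\def\PSL{\mathrm{PSL}_2(\F_p)}

\begin{document}
\title{Generic Behavior of Quadratic Irrationals of a Given Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the continued fractions of the reduced quadratic irrationals of discriminant $t^2-4$, for one value of $t$ and without any average. We prove that $(\log t)^{1/2-\theta}$ observations, spread along the whole period, behave as they do on a generic trajectory. We deduce the logarithmic asymptotics of the proportion of periods whose digits are at most $M$, as soon as $M\ge(\log t)^{1/2+\theta}$. In particular, $t$ is the trace of a closed geodesic with such small digits. The results hold for every large $t$ for which the Hecke $L$-functions of $\mathbb Q(\sqrt{t^2-4})$ have a zero-free half-plane. By known results, this leaves out only $N^{o(1)}$ integers $t\le N$.
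\end{abstract}
\maketitle

\section{Introduction}

\subsection{General framework.}
Cesaratto and Vall\'ee \cite{CV} show that periodic continued fractions of size at most $N$ imitate generic ones. Additive costs are Gaussian, and the probability that no digit exceeds $M$ is close to $N^{2(\sigma_M-1)}$, where
\[
\sigma_M=1-\frac{6}{\pi^2M}+O\Big(\frac{\log M}{M^2}\Big)
\]
is a Hausdorff dimension. Their method uses Dirichlet series, and so it needs the average over the size.

The main arithmetic questions concern one size at a time. Bourgain and Kontorovich \cite{BK} conjecture that every large integer is the trace of a period with bounded digits. This is the analog of Zaremba's conjecture for quadratic irrationals. A typical period of trace $t$ has a digit of order $\log t$. Going below this order means controlling a rare event that involves the whole period. We do this down to the square root of $\log t$.

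\subsection{Quadratic irrationals and lattices.}\label{lat}
For an integer $t\ge4$, let
\[
D=t^2-4,\quad \epsilon=\tfrac12(t+\sqrt D),\quad L=2\log\epsilon,\quad K=\mathbb Q(\sqrt D),\quad \cO=\Z[\epsilon].
\]
The reduced quadratic irrationals of discriminant $D$ have size $\epsilon$ in the sense of \cite{CV}. Each of the $h$ proper classes of primitive forms of discriminant $D$ carries a periodic sequence of digits $(m_j)$. The matrix of its minimal even period has trace $t$. We denote by $\pi(t,M)$ the proportion of classes whose digits are all at most $M$.

Let $X$ be the space of unimodular lattices in $\R^2$, with Haar probability $\mu$ and geodesic flow $a_s=\mathrm{diag}(e^{s/2},e^{-s/2})$. The field $K$ acts on $\R^2$ through its two embeddings. Let $G\subset X$ be the set of lattices whose ring of multipliers in $K$ is $\cO$. It consists of $h$ closed orbits of length $L$. The class of $x\in G$ is that of the form $v\mapsto\sqrt D\,v_1v_2$ on $x$. Let $\mu_t$ be the uniform probability on $G$.

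A real function $f$ on $X$ is \emph{$Q$-regular} if $|f|\le1$ and $|f(gx)-f(x)|\le Q\|g-1\|$ for all $x\in X$ and $g\in\mathrm{SL}_2(\R)$.

\subsection{Statement of the main results.}
We use the following weak form of the Riemann hypothesis for $K$.

\medskip\noindent
$(Z_\delta)$ \emph{Let $\psi$ be any unitary Hecke character of $K$ whose conductor has norm at most $t^3$ and whose archimedean part is, up to signs, $|\alpha/\alpha'|^{i\nu}$ with $|\nu|\le4$. Then $L(s,\psi)\ne0$ for $\Re s>1-\delta$, $|\Im s|\le t$.}
\medskip

Throughout, $\delta,\theta\in\,]0,1/10[$ are fixed.

\begin{theorem}\label{digits}
If $t$ is large and satisfies $(Z_\delta)$, then, for $(\log t)^{1/2+\theta}\le M\le\log t$,
\[
\log\pi(t,M)=-\frac{12}{\pi^2}\,\frac{\log t}{M}\left[1+O\left(\frac{\sqrt{\log t}}{M}\right)\right].
\]
In particular, some quadratic irrational of discriminant $t^2-4$ has a period whose digits are all $O((\log t)^{1/2+\theta})$.
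\end{theorem}

The constant agrees with the average result of \cite[Section 5.3]{CV}. The theorem follows from a mixing property whose order grows with $t$.

\begin{theorem}\label{mixing}
There is an absolute constant $C_0$ such that the following holds when $t$ is large and satisfies $(Z_\delta)$. Let $k\le L^{1/2-\theta}$, let $f_1,\dots,f_k$ be $e^{3\sqrt L}$-regular, and let $s_1\le\dots\le s_k\le s_1+L-C_0\sqrt L$. Then
\[
\Big|\int\prod_{j}f_j(a_{s_j}x)\,d\mu_t(x)-\int\prod_{j}f_j(a_{s_j}x)\,d\mu(x)\Big|\le\exp(-L^{1/2-\theta}).
\]
\end{theorem}

Some condition on $s_k-s_1$ is needed, since the orbits close up at time $L$. There are only about $e^{L/2}$ orbits, so they cannot be equidistributed among all trajectories of length $cL$ when $c>1/2$. The theorem nevertheless allows the observations to go around the whole period.

\begin{theorem}\label{uncond}
For every $\theta'>0$ there is $\delta>0$ such that $(Z_\delta)$, and with it the two theorems above, holds for all $t\le N$ with $O(N^{\theta'})$ exceptions.
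\end{theorem}

A zero-free half-plane for Dirichlet $L$-functions is proven in the recent preprint \cite{OAI}, which is used in Theorem \ref{uncond} only. Half-planes for Hecke $L$-functions over general number fields are announced in \cite{Liu}. We have not checked that this covers characters of infinite order. Our statements for \emph{every} large $t$ are therefore conditional on $(Z_\delta)$. We do not reach bounded digits.

\subsection{Description of the methods.}
The set $G$ is a group, and multiplication by a split prime ideal preserves $\mu_t$. We cut the period into blocks. On the observed blocks, we record the position of $x$ and of its translates by a random ``box'' of ideals.

\emph{Step 1.} Conditionally on this record, we consider the reductions modulo a new prime $p$ of the reduced bases at $d$ places of the period. Once recentered, their law is almost invariant under translation. Hence it is almost constant, and so almost uniform on a subgroup of $\mathrm{PGL}_2(\F_p)^d$.

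\emph{Step 2.} If this subgroup is small for many $p$, we obtain congruences, and then identities between integer matrices. Counting excludes these identities.

\emph{Step 3.} The translates of $x$ now look like random Hecke neighbors at one place, independently of the others. Averaging over a box of $2^r$ ideals turns this qualitative statement into an error $e^{-cr}$. This is small enough for inclusion--exclusion.

\subsection{Comparison with already known results.}
For one fixed function, Theorem \ref{mixing} is a case of Duke's theorem; see \cite{ELMV} for a proof in the line of Linnik's method. The case of two fixed functions belongs to the mixing conjecture of Michel and Venkatesh \cite{MV}. That conjecture is studied, mainly for imaginary fields, in \cite{Kh,BBK,BBR,Mix}. To our knowledge, no published result has an order that grows with the discriminant.

For rationals with a fixed denominator, a Gaussian law is obtained in \cite{FD}. Shkredov \cite{Sh} and Zhang \cite{Zh} have announced a proof of Zaremba's conjecture. They use the action of $\mathrm{SL}_2(\Z/q\Z)$ on the numerators, which has no known counterpart for a fixed trace.

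Several of our ideas are borrowed. Averaging over small split primes goes back to Linnik. The principle that a constant recentered conditional measure is a Haar measure comes from measure rigidity \cite{Ru,KS}. Steps 1 and 2 are a finite substitute for the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}, which Khayutin \cite{Kh} applied to the mixing conjecture. Expansion in class groups is used as in \cite{JMV}. The size of the box is chosen by an entropy decrement, as in \cite{Tao}.

\subsection{Plan of the paper.}
Section 2 introduces the records. Section 3 performs Steps 1 and 2. Section 4 performs Step 3 and proves Theorems \ref{mixing} and \ref{digits}. Section 5 proves Theorem \ref{uncond} and discusses extensions. Two standard estimates are proven in the Annex. Quoted theorems carry letters.

\section{Presentation of the main objects}

Until Section 5, the integer $t$ is large and satisfies $(Z_\delta)$. Implied constants may depend on the fixed exponents. The letter $H$ with an argument denotes Shannon entropy, and $\|\cdot\|_1$ is the $\ell^1$ norm on measures.

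\subsection{Known tools.}
For squarefree $b$, let $T_bf(x)$ be the mean of $f$ over the sublattices of index $b$ in $x$, rescaled to covolume $1$. This operator commutes with $\mathrm{SL}_2(\R)$ and preserves regularity.

\begin{known}[Kim--Sarnak \cite{Kim}]\label{hecke}
If $\mu(f)=0$ and all prime factors of $b$ are large, then $\|T_bf\|_2\le b^{-1/4}\|f\|_2$.
\end{known}

\begin{known}[Ratner \cite{Ra}]\label{ratner}
There is $c>0$ such that $Q$-regular functions, $Q\ge1$, satisfy $\mu(f\cdot f'\circ a_\tau)-\mu(f)\mu(f')\ll Q^2e^{-c\tau}$ for $\tau\ge0$.
\end{known}

\begin{known}[Warren; see \cite{PR}]\label{warren}
A family of $N\ge2$ real polynomials of bounded degree in four variables has $N^{O(1)}$ sign patterns, zeros included.
\end{known}

The class number formula and $(Z_\delta)$ give $tL^{-O(1)}\ll h\ll t$. Let $\lambda_1(x)$ be the length of a shortest vector of $x$. On $G$ we have $\lambda_1\ge D^{-1/4}$, because $|v_1v_2|\ge D^{-1/2}$ for nonzero $v\in x$. The next two lemmas are proven in the Annex.

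\begin{lemma}\label{cusp}
For $0<\varrho<1$, one has $\mu_t(\lambda_1<\varrho)\ll L^{O(1)}\varrho^2$.
\end{lemma}

\begin{lemma}\label{gap}
There is an absolute constant $C_0\ge1$ with the following property. Let $F$ and $F'$ be products of at most $L$ functions $f_j\circ a_{s_j}$, where the $f_j$ are $e^{3\sqrt L}$-regular. If all times in $F'$ exceed all times in $F$ by $C_0\sqrt L$, then $|\mu(FF')-\mu(F)\mu(F')|\le e^{-\sqrt L}$.
\end{lemma}

\subsection{Steps, boxes and frames.}
The elements of $G$ are the invertible $\cO$-ideals multiplied by elements of $(\R^\times)^2$, up to positive scalars. The product of ideals makes $G$ a compact abelian group with Haar probability $\mu_t$.

Let $P=L^{10/\delta}$. Let $\cP$ be the set of prime ideals of $\cO$ whose norm is a prime in $[P,2P]$ not dividing $D$. A \emph{step} is a pair $\bu=(\fq,\sigma)\in\cP\times[0,1]$, and random steps are uniform. With $q=N\fq$, a step acts on $G$ by the translation
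\[
x\bu=q^{-1/2}a_\sigma(\fq x).
\]
The map $\iota=q^{1/2}a_{-\sigma}$ sends $x\bu$ onto the sublattice $\fq x$ of $x$.

A \emph{$j$-box} $\cB$ is a sequence of $j$ steps, chosen independently when $\cB$ is random. For $S\subset\{1,\dots,j\}$, we write $\bu_S$ for the composition of the steps indexed by $S$, and $\sigma_S$ for the sum of their times. The composed inclusion is $\iota_S:x\bu_S\to x$.

Let $\fp\in\cP$ have norm $p$. A \emph{frame} of $x$ is an $\cO$-linear surjection
\[
\varphi:x\to\cO/\fp\times\cO/\bar\fp=\F_p^2,
\]
taken up to scalars. Framed lattices $\tilde x=(x,\varphi)$ form a compact abelian group $G_\fp$. It is an extension of $G$ by the diagonal torus $\mathbb T$ of $\Gamma_p=\mathrm{PGL}_2(\F_p)$. A step with $q\ne p$ acts on $G_\fp$ by the translation $(x,\varphi)\mapsto(x\bu,\varphi\iota)$.

\begin{lemma}\label{expand}
One has $|\cP|\asymp P/\log P$, and $|\E_\bu\,\chi(\bu)|\le1/2$ for every nontrivial character $\chi$ of $G$. The same bound holds for $G_\fp$, with steps restricted to $q\ne p$.
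\end{lemma}

\begin{proof}
Write $\chi(a_s)=e^{i\nu s}$. If $|\nu|>4$, the average over $\sigma$ suffices. Otherwise $\fq\mapsto\chi(\fq,0)$ is a Hecke character of the kind described in $(Z_\delta)$. It is nontrivial: if it were trivial, then $\nu=0$, and $\chi=1$ because ideals prime to $pD$ meet every component of the group. By the explicit formula \cite[Chapter 5]{IK}, its sum over $\cP$ is $O(P^{1-\delta}L^3)$. The trivial character gives the size of $\cP$ in the same way.
\end{proof}

\subsection{Blocks and records.}
Fix a small $\kappa>0$. We consider parameters $k\ge1$, $r$ and $g$, with $r$ and $n=L/g$ integers, such that
\begin{equation}\label{param}
kL^\kappa\le r\le gL^{-\kappa},\qquad kg\le L^{1-\kappa}.
\end{equation}
Put $r^*=\lfloor rL^{\kappa/3}\rfloor$ and $R=\exp(rL^{2\kappa/3})$. Then $\log R=o(g)$. All our boxes have at most $r^*$ steps, so the product of their norms is at most $Re^{-r^*}$.

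Let $\beta(x)\in\mathrm{SL}_2(\R)$ be the matrix whose columns form an oriented reduced basis of $x$, with ties broken lexicographically. Thus $\|\beta(x)\|\asymp1/\lambda_1(x)$. \emph{Block} $i$ is the time interval $[ig,(i+1)g[$. For $x\in G$ and $i\in\Z$, the matrix $\beta_i(x)=a_{-ig}\beta(a_{ig}x)$ is a basis of $x$. Define
\[
w_i=\beta_i^{-1}\beta_{i+1},\qquad \gamma_i=\beta_i^{-1}a_L\beta_i,\qquad N_{i,S}(x)=\beta_i(x)^{-1}\iota_S\,\beta_i(x\bu_S).
\]
These are integer matrices with entries $t^{O(1)}$. The matrix $\gamma_i$ represents multiplication by $\epsilon$. It has trace $t$ and determines the orbit of $x$.

The \emph{cell} $c_i(x)$ is the matrix $\beta(a_{ig}x)$ with entries rounded down to multiples of $e^{-5g}$. We call $x$ \emph{tame at $i$} if $\|c_i(x)\|\le R$. By Lemma \ref{cusp}, this fails with probability at most $1/R$.

The \emph{record} of block $i$ for the box $\cB$ is the random variable on $(G,\mu_t)$
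\[
Z_i(\cB)=\big(c_i(x\bu_S),\ w_i(x\bu_S),\ N_{i,S}(x)\big)_S .
\]
Since $\beta_{i+n}=a_{-L}\beta_i$, it depends only on $i$ modulo $n$. For $A\subset\Z/n\Z$, put $Z_A=(Z_i)_{i\in A}$. Entropies are always computed with the box fixed.

\begin{lemma}\label{entropy}
One has $H(c_i)\ll g$, $H(Z_i\mid c_i)=o(g)$ and $H(Z_A)\ge g|A|/3$.
\end{lemma}

\begin{proof}
Let $Q$ be the product of the norms in the box. The matrix $\gamma_i$ modulo $Q$ determines all the sublattices $\iota_S(x\bu_S)$ in the basis $\beta_i$. Given these, $Z_i$ is determined by comparisons between lengths or coordinates of lattice vectors, and between coordinates and multiples of $e^{-5g}$. These are sign conditions of degree at most $2$ in the entries of $\beta(a_{ig}x)$. There are $t^{O(1)}$ relevant conditions in all. By Theorem \ref{warren}, $Z_i$ takes $t^{O(1)}$ values. Events of probability $O(1/R)$ therefore contribute $O(1)$ to the entropies.

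There are $e^{O(g)}$ tame cells, whence the first bound. Now fix $c_i$, and consider the lattices that are tame at $i$ and $i+1$. Their matrices $\beta(a_{ig}x)$ differ by left factors $1+O(Re^{-5g})$, which stay close to $1$ after conjugation by $a_g$. So, in the basis $\beta_i$, the vectors of all reduced bases involved in $Z_i$ belong to one set of $R^{O(1)}$ integer vectors. Each coordinate to be rounded stays in an interval of length $R^{O(1)}e^{-5g}$. Only $R^{O(1)}$ conditions remain, and $Z_i$ takes $R^{O(1)}$ values. This proves the second bound.

Finally, $w_0\cdots w_{n-1}=\gamma_0^{-1}$, so $H(w_0,\dots,w_{n-1})\ge\log h\ge L/3$. The sequence $(w_i)$ is stationary, and the translates of $A$ cover each block $|A|$ times. Shearer's inequality gives the third bound.
\end{proof}

Some blocks outside $A$ might be determined by $Z_A$. We remove this possibility by enlarging $A$.

\begin{lemma}\label{closure}
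Every nonempty set of at most $k$ blocks lies in a set $A$, with $|A|\ll k$, that has the following property. For each $b\notin A$ and $j\le2r$, a random $j$-box satisfies
\begin{equation}\label{free}
H(c_b\mid Z_A(\cB))\ge g/10
\end{equation}
with probability $1-O(L^{-\kappa/3})$.
\end{lemma}

\begin{proof}
Let $\cB^*$ be a random $r^*$-box. Among the sets containing the given one, choose $A$ to minimize $\E\,H(Z_A(\cB^*))-g|A|/6$. By Lemma \ref{entropy}, the minimum is $O(kg)$ and is at least $g|A|/6$. Thus $|A|\ll k$.

By minimality, $\E\,H(Z_b\mid Z_A)\ge g/6$. Hence $\E\,H(c_b\mid Z_A(\cB^*))\ge g/7$. Suppose that \eqref{free} fails with probability $\omega$. The box $\cB^*$ contains $N=\lfloor r^*/2r\rfloor$ independent $j$-boxes, and conditioning decreases entropy. So $g/7\le g/10+O((1-\omega)^Ng)$, which gives $\omega\ll1/N$.
\end{proof}

\section{Conditional laws modulo a prime}

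Fix a set $A$ as in Lemma \ref{closure}. As $|A|=o(n)$, it is a union of $d\ll k$ maximal arcs, numbered in any order. Lift each arc to an interval of $\Z$, and let $i_1,\dots,i_d$ be their first elements. For $\tilde x=(x,\varphi)\in G_\fp$, put
\[
\xi(\tilde x)=(\xi_1,\dots,\xi_d)\in\Gamma_p^d,\qquad \xi_l=\varphi\circ\beta_{i_l}(x).
\]
Write $Z=Z_A(\cB)$, and let $\pi_Z$ be the law of $\xi$ given $Z$. The \emph{recentered law} is
\[
\nu_{\tilde x}=\pi_{Z(x)}\,\xi(\tilde x)^{-1}.
\]
A \emph{conditional pair} $(\tilde x,\tilde y)$ consists of two uniform points of $G_\fp$ that have the same record and are independent given it. The law of $(x,y)$ does not depend on $\fp$.

\subsection{The recentered law is uniform on a subgroup.}

\begin{proposition}\label{subgroup}
Let $\eta=L^{-\kappa/20}$. There is $j\in[r,2r]$ such that the following holds with probability at least $1-\eta$ over a random $j$-box and a random $\fp\in\cP$. Some subgroup $\mathsf H\subset\Gamma_p^d$, containing the diagonally embedded torus $\mathbb T$, satisfies
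\begin{equation}\label{good}
\E_{\tilde x}\|\nu_{\tilde x}-\mathrm{unif}_{\mathsf H}\|_1\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Invariance.} The mean of $H(\xi\mid Z_A(\cB))$ over $\fp$ and over $j$-boxes is nonincreasing in $j$, and it is $O(k\log L)$. Choose $j\in[r,2r]$ at which its next decrement is $O(k\log L/r)=O(L^{-\kappa/2})$.

Let $Z^+$ be the record for $\cB$ followed by a new step $\bu$ with $q\neq p$, and put $I=H(\xi\mid Z)-H(\xi\mid Z^+)$. The record $Z^+(x)$ determines $Z(x)$ and $Z(x\bu)$. It also determines the tuple $N$ of transition matrices such that $\xi(\tilde x\bu)=\xi(\tilde x)N$. Since $\bu$ preserves Haar measure,
\[
H(\xi(\tilde x\bu)\mid Z(x\bu))-H(\xi(\tilde x\bu)\mid Z^+(x))=I .
\]
By Pinsker's inequality, both $\nu_{\tilde x}$ and $\nu_{\tilde x\bu}$ are at mean distance at most $\sqrt{2I}$ from $\pi_{Z^+(x)}\xi(\tilde x)^{-1}$. Averaging over all variables gives $\E\|\nu_{\tilde x}-\nu_{\tilde x\bu}\|_1\ll L^{-\kappa/4}$.

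\emph{Constancy.} Consider the $\ell^2$-valued function $F(\tilde x)=\sqrt{\nu_{\tilde x}}$. Parseval's identity and Lemma \ref{expand} bound its variance by $\E\|F(\tilde x)-F(\tilde x\bu)\|_2^2$. Probability measures satisfy
\[
\|\sqrt\nu-\sqrt{\nu'}\|_2^2\le\|\nu-\nu'\|_1\le2\|\sqrt\nu-\sqrt{\nu'}\|_2 .
\]
Put $\nu=\E_{\tilde x}\nu_{\tilde x}$. It follows that $\E_{\tilde x}\|\nu_{\tilde x}-\nu\|_1$ has mean $O(L^{-\kappa/8})$ over $(\cB,\fp)$. With probability at least $1-\eta$, it is at most $\omega=L^{-\kappa/16}$. Fix such a pair $(\cB,\fp)$.

\emph{The subgroup.} For a conditional pair, $z=\xi(\tilde y)\xi(\tilde x)^{-1}$ has law $\nu$, and $\nu_{\tilde y}z=\nu_{\tilde x}$. So $\rho(z)=\|\nu z-\nu\|_1$ has $\nu$-mean at most $2\omega$. The function $\rho$ is symmetric and subadditive, and $E=\{\rho\le20\omega\}$ has measure at least $0.9$.

If $\rho(z)\le1$, then $\nu(Ez^{-1})\ge0.4$. Thus $z\in E^{-1}E$ and $\rho(z)\le40\omega$. Consequently $\mathsf H=\{\rho\le1\}$ is a group, and $\nu(\mathsf H)\ge1-2\omega$. Averaging $\nu z$ over $z\in\mathsf H$ gives $\|\nu-\mathrm{unif}_{\mathsf H}\|_1\ll\omega$. Finally, $\nu$ is left invariant under $\mathbb T$, because $Z$ ignores the frame. Hence $\mathbb T\subset\mathsf H$.
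\end{proof}

\subsection{The subgroup is large.}

\begin{proposition}\label{large}
Fix a box that satisfies \eqref{free} for the blocks adjacent to the first arc. Among the ideals $\fp$ for which there is a subgroup $\mathsf H\supset\mathbb T$ as in \eqref{good}, all but $O(L^3)$ satisfy
\begin{equation}\label{contain}
\mathsf H\supset\PSL\times1\times\dots\times1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $(x,y)$ be a conditional pair, and write $\gamma_x=\gamma_{i_1}(x)$. By \eqref{good}, the element $z=\xi(\tilde y)\xi(\tilde x)^{-1}$ lies in $\mathsf H$ with probability at least $1-\eta$. We use two remarks.

$(a)$ A nonzero integer of size $t^{O(1)}$ has $O(L)$ prime factors. Suppose that a random integer of this size is divisible by $p$ with probability at least $1-\eta$, for each of $L^{3/2}$ primes $p$. Then it vanishes with probability $1-o(1)$.

$(b)$ The matrix $\gamma_y$ cannot lie, with probability $1-o(1)$, in a list of $t^{0.9}$ matrices determined by $x$. Indeed $\gamma_y$ takes $t^{O(1)}$ values, and
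\[
H(\gamma_y\mid x)=H(\gamma_y\mid Z)\ge\log h-O(kg)=(1-o(1))\log t .
\]

\emph{The first projection.} By Dickson's classification, a proper subgroup of $\Gamma_p$ containing $\mathbb T$ preserves a coordinate axis or the pair of axes. The matrix $\xi_1\gamma_x\xi_1^{-1}$ is diagonal, with entries $\epsilon^{\pm1}$ modulo $\fp$. So, if the first projection of $\mathsf H$ is proper and $z\in\mathsf H$, the matrices $\gamma_x$ and $\gamma_y$ share an eigenline modulo $p$. Then $p$ divides $\det(\gamma_x\gamma_y-\gamma_y\gamma_x)$.

Suppose that the projection is proper for $L^2$ primes. By $(a)$, this determinant vanishes with probability $1-o(1)$. The two matrices then share an eigenline, and also its Galois conjugate. Hence $\gamma_y=\gamma_x^{\pm1}$, contrary to $(b)$.

\emph{Reduction to two arcs.} Suppose that the first projection is onto and that \eqref{contain} fails. We use the commutator argument of Goursat and Ribet. For $l\ge2$, let $K_l$ be the kernel of the $l$-th projection of $\mathsf H$. Its first projection is normal in $\Gamma_p$, so it is trivial or contains the perfect group $\PSL$. If the second case held for every $l$, the iterated commutator of $K_2,\dots,K_d$ would give \eqref{contain}.

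So, for some $l\ge2$, the first coordinate on $\mathsf H$ is a function of the $l$-th. This function is an automorphism of $\Gamma_p$ that fixes $\mathbb T$ pointwise. Therefore $z_l=\tau z_1\tau^{-1}$ on $\mathsf H$, for some $\tau\in\mathbb T$. As $d\le L$, it suffices to show that one index $l$ cannot occur for $L^2$ primes. Assume that it does.

\emph{An identity over the integers.} Put $M_x=\beta_{i_l}(x)^{-1}\beta_{i_1}(x)$, so that $\xi_l=\xi_1M_x^{-1}$. Write $\tau=u_p+v_p\,\mathrm{diag}(\epsilon,\epsilon^{-1})$. Then $\tau\xi_1=\xi_1(u_p+v_p\gamma_x)$. After comparing determinants, the relation $z_l=\tau z_1\tau^{-1}$ becomes
\begin{equation}\label{cong}
M_x(u_p+v_p\gamma_x)\equiv\pm M_y(u_p+v_p\gamma_y)\pmod p .
\end{equation}
With probability at least $1-2\eta$, this holds for half of our primes. By $(b)$, there is such a pair with $\gamma_x\ne\gamma_y$, and one sign occurs for $L^2/4$ primes.

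For this pair and this sign, the integer matrices $M_x\mp M_y$ and $M_x\gamma_x\mp M_y\gamma_y$ are not both zero. They are linearly dependent modulo $L^2/4$ primes, hence over $\mathbb Q$. Their primitive relation $(u,v)\in\Z^2$ has size $t^{O(1)}$, and it is proportional to $(u_p,v_p)$ for all but $O(L)$ of these primes.

We now return to a random pair. Put $V_x=M_x(u+v\gamma_x)$, and apply $(a)$ to the entries of $V_x\otimes V_x-V_y\otimes V_y$. We obtain
\begin{equation}\label{ident}
M_x(u+v\gamma_x)=\pm M_y(u+v\gamma_y)\qquad\text{with probability }1-o(1).
\end{equation}

Let $m$ be the absolute value of the norm of $u+v\epsilon$. After multiplication by a power of $\epsilon$, both conjugates of this number are at most $\sqrt{m\epsilon}$ in absolute value. Their difference is a multiple of $\sqrt D$. So either $m\ge t/5$, or the difference is zero. In the second case $u+v\epsilon=\pm\epsilon^e$ for some $e\in\Z$, since $(u,v)$ is primitive.

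\emph{Case $m\ge t/5$.} By \eqref{ident}, the rows of $u+v\gamma_x$ and of $u+v\gamma_y$ span the same lattice $\mathcal M$, of index $m$ in $\Z^2$. We have $\gcd(v,m)=1$, and $\gamma_x$ is not scalar modulo any prime. Thus $\Z^2/\mathcal M$ is cyclic, and the rows of $\gamma_y-\gamma_x$ lie in $\mathcal M$.

The traceless integer matrices with rows in $\mathcal M$ form a lattice of rank $3$ and index $m^2$, on which $m$ divides the determinant. This is seen by conjugating $\mathcal M$ to $\Z\times m\Z$. Let $e_1,e_2,e_3$ be a reduced basis, ordered by length. Then $\|e_3\|\gg m^{2/3}$. Also $\|e_2\|\gg m^{1/2}$, for otherwise the nondegenerate ternary form $\det$ would vanish on the plane spanned by $e_1,e_2$.

A rational line of matrices of trace $t$ contains at most two matrices of determinant $1$. Otherwise it would lie on this quadric, and its points would have a rational eigenvector. For tame $x,y$ we have $\|\gamma_y-\gamma_x\|\ll tR^2\le t^{1.01}$. Counting the lines parallel to $e_1$, we find
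\[
\ll(1+t^{1.01}m^{-1/2})(1+t^{1.01}m^{-2/3})\ll t^{0.86}
\]
possible values of $\gamma_y$ for each $x$. This contradicts $(b)$.

\emph{Case $u+v\epsilon=\pm\epsilon^e$.} Put $i'=i_l+en$. Then $M_x\gamma_x^e=\beta_{i'}^{-1}\beta_{i_1}$, and \eqref{ident} reads
\[
\Delta:=\beta_{i_1}(y)\beta_{i_1}(x)^{-1}=\pm\beta_{i'}(y)\beta_{i'}(x)^{-1}.
\]
The cells of $x$ and $y$ agree at $i_1$ and at $i'$. So, for tame pairs, $a_s\Delta a_{-s}$ equals $1+O(Re^{-5g})$ at $s=i_1g$, and equals $\pm1+O(Re^{-5g})$ at $s=i'g$. Its diagonal entries do not depend on $s$, and the other entries are monotone in absolute value. Hence it equals $1+O(Re^{-5g})$ at all intermediate times.

Between $i_1$ and $i'$ lies a block $b\notin A$ adjacent to the first arc. If $x$ and $y$ are tame at $b$, then
\[
\beta(a_{bg}y)=(1+O(Re^{-5g}))\,\beta(a_{bg}x)\,N,
\]
where $N$ is an integer matrix of norm $O(R^2)$. Given $x$, the cell $c_b(y)$ thus lies in a list of $R^{O(1)}$ values with probability $1-o(1)$. There are $e^{O(g)}$ tame cells, and the others contribute $O(1)$ to the entropy. Therefore $H(c_b\mid Z)=H(c_b(y)\mid x)=o(g)$, contrary to \eqref{free}.
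\end{proof}

\subsection{Conclusion of Section 3.}
Let $J=j+1$, with $j$ as in Proposition \ref{subgroup}. Consider a $J$-box, with ideals $\fq_1,\dots,\fq_J$ of norms $q_1,\dots,q_J$. In the basis $\beta_{i_l}(x)$, the sublattice $\fq_ax$ defines a line $Y_{l,a}\in\mathbb P^1(\F_{q_a})$. Put
\[
Y=(Y_{1,a})_{a\le J},\qquad W=\big(Z_A(\emptyset),\ (Y_{l,a})_{l\ge2,\,a\le J}\big),
\]
where $\emptyset$ is the box without steps.

\begin{proposition}\label{deficit}
The deficit $\sum_a\log(q_a+1)-H(Y\mid W)$ has mean $o(r)$ over $J$-boxes.
\end{proposition}

\begin{proof}
Let $\cB_a$ be the box with step $a$ deleted. Its record determines $Z_A(\emptyset)$ and all the lines of the other steps. By the chain rule,
\[
H(Y\mid W)\ge\sum_aH\big(Y_{1,a}\mid Z_A(\cB_a),Y_{2,a},\dots,Y_{d,a}\big).
\]
Take $\fp=\fq_a$, which is independent of $\cB_a$. Then $Y_{l,a}$ is the inverse image of a fixed axis under $\xi_l$. By Lemma \ref{closure} and Propositions \ref{subgroup} and \ref{large}, both \eqref{good} and \eqref{contain} hold with probability $1-O(\eta)$.

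In that case $\pi_Z$ is at mean distance at most $\eta$ from a law that is left invariant under $\PSL\times1\times\dots\times1$. So the law of $Y_{1,a}$ given $Z,\xi_2,\dots,\xi_d$ is at mean distance at most $2\eta$ from the uniform law. Each term of the sum therefore has mean deficit $O(\eta\log L)=o(1)$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Decoupling of one arc.}
We keep the notation of Section 3. Let $f_1,\dots,f_k$ be $e^{3g}$-regular, and let the times $s_j$ lie in the blocks of the lifted arcs. Let $F_l$ be the product of the functions $f_j\circ a_{s_j}$ that belong to arc $l$. Put $F^\circ=F_1-\mu(F_1)$.

\begin{proposition}\label{decouple}
Assume that
\begin{equation}\label{hyp}
\mu_t\big(T_{b'}|T_bF^\circ|\big)\le e^{-r}
\end{equation}
for all coprime squarefree $b,b'$ with prime factors in $[P,2P]$ and $b\ge P^{r/8}$. Then $\mu_t(F^\circ F_2\cdots F_d)\ll e^{-cr}$ for an absolute $c>0$.
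\end{proposition}

\begin{proof}
Let $\Phi=F^\circ F_2\cdots F_d$. The norms in a random $J$-box are distinct with probability $1-o(1)$, and we fix such a box. For $y\in\prod_a\mathbb P^1(\F_{q_a})$, let $x[y_S]$ be the rescaled sublattice of $x$ defined, in the basis $\beta_{i_1}(x)$, by the lines $y_a$ with $a\in S$. Set
\[
\Sigma(x,y)=2^{-J}\sum_SF^\circ\big(a_{\sigma_S}x[y_S]\big)\prod_{l\ge2}F_l(x\bu_S).
\]
Then $\Sigma(x,Y(x))$ is the box average $2^{-J}\sum_S\Phi(x\bu_S)$.

\emph{Uniform lines.} Let $y$ be uniform and independent of $x$. In $\E\,\Sigma^2$, consider the term indexed by $(S,S')$, and average first over the lines in $S\setminus S'$. The term is at most $2\mu_t(T_{b'}|T_bF^\circ|)$, where $b$ and $b'$ are the products of the norms over $S\setminus S'$ and $S\cap S'$. All but an exponentially small proportion of the pairs have $|S\setminus S'|\ge J/8$. So \eqref{hyp} gives $\E\,\Sigma^2\ll e^{-3cr}$ for an absolute $c\in\,]0,1/10[$.

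\emph{The true lines.} Let $x,x'$ be tame on $A$ and have the same value of $W$. Since their matrices $w_i$ agree, $\Delta_l=\beta_i(x')\beta_i(x)^{-1}$ does not depend on $i$ in arc $l$. Since their cells agree,
\[
a_s\Delta_la_{-s}=1+O(R^2e^{-4g})
\]
at all times $s=s_j+\sigma_S$ of this arc. Moreover, $\Delta_l$ maps each sublattice of $x$ used by arc $l$ in $\Sigma(x,y)$ to the corresponding sublattice of $x'$. Hence $|\Sigma(x,y)-\Sigma(x',y)|\le e^{-g/2}$ for every $y$.

Let $E$ be the set of pairs $(W(x),y)$ such that $x$ is tame on $A$ and $|\Sigma(x,y)|>2e^{-cr}$. For uniform lines, Chebyshev's inequality shows that $E$ has probability $O(e^{-cr})$. The relative entropy of the law of $(W,Y)$ with respect to the law of $(W,y)$ is the deficit of Proposition \ref{deficit}. Restricting it to the partition $\{E,E^c\}$ gives
\[
\mathbb P[(W,Y)\in E]\cdot(cr-O(1))\le\text{deficit}+\log2 .
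\]
So, with probability $1-o(1)$ over $x$ and the box, the box average of $\Phi$ is at most $2e^{-cr}$ in absolute value.

\emph{Return to the mean.} The box average multiplies a character $\chi$ by $\prod_a(1+\chi(\bu_a))/2$. For $\chi\ne1$, this has mean square at most $(3/4)^J$ by Lemma \ref{expand}. So the box average is also within $e^{-cr}$ of $\mu_t(\Phi)$ with probability $1-o(1)$. Thus $|\mu_t(\Phi)|\le3e^{-cr}$.
\end{proof}

\subsection{Proof of Theorem \ref{mixing}.}
We apply Proposition \ref{decouple} twice.

\emph{One function.} Take $k=1$, $r=\lceil L^{1-\theta/2}\rceil$, $g\asymp L^{1-\theta/4}$ and $\kappa=\theta/5$. Let $f$ be $e^r$-regular. Place it at time $0$, in the first arc, and put the function $1$ on the other arcs.

The function $\Psi=T_{b'}|T_bF^\circ|$ has Lipschitz constant at most $e^r$. By Theorem \ref{hecke}, $\mu(\Psi)\le P^{-r/32}$. Suppose that $\lambda_1(x)\ge e^{-r}$ and $\Psi(x)\ge e^{-2r}$. Then $\Psi\gg e^{-2r}$ on an embedded ball of radius $\asymp e^{-3r}$. This gives $\mu(\Psi)\gg e^{-11r}$, which is false. Together with Lemma \ref{cusp}, this proves \eqref{hyp}. We conclude that
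\begin{equation}\label{duke}
\mu_t(f)-\mu(f)\ll\exp(-cL^{1-\theta/2})\quad\text{if $f$ is $\exp(L^{1-\theta/2})$-regular.}
\end{equation}

\emph{Several functions.} Take $n=\lfloor\sqrt L\rfloor$, $g=L/n$, $r=\lceil L^{1/2-\theta/2}\rceil$ and $\kappa=\theta/3$. Apply Lemma \ref{closure} to the blocks within distance $C_0\sqrt L$ of some $s_j$. There are $O(L^{1/2-\theta})$ of them, so \eqref{param} holds.

Each arc lasts a time $O(L^{1-\theta})$. After a time shift, which preserves $\mu$ and $\mu_t$, the function $\Psi/2$ is therefore $\exp(L^{1-\theta/2})$-regular. So \eqref{hyp} follows from \eqref{duke} and Theorem \ref{hecke}. Any arc may be taken as the first, and any $F_l$ may be replaced by $1$. Removing the arcs one at a time, we obtain
\[
\mu_t(F_1\cdots F_d)=\mu(F_1)\cdots\mu(F_d)+O(de^{-cr}).
\]
Cut the sequence $(s_j)$ into clusters at its gaps of length at least $C_0\sqrt L$. By hypothesis, the gap between $s_k$ and $s_1+L$ is one of them. Each cluster lies in a single arc. By Lemma \ref{gap}, both $\prod_l\mu(F_l)$ and $\mu(\prod_jf_j\circ a_{s_j})$ are within $ke^{-\sqrt L}$ of the product of the Haar integrals of the clusters. The theorem follows. \qed

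\subsection{Proof of Theorem \ref{digits}.}
We keep $n=\lfloor\sqrt L\rfloor$ and $g=L/n$.

\emph{Large digits.} By Perron's formula, the supremum of $1/|v_1v_2|$ over nonzero $v\in x$ lies between $\max m_j$ and $\max m_j+2$. Call a pair $\pm v$ of primitive vectors a \emph{hit} if $|v_1v_2|<1/M$, and call $\log|v_2/v_1|$ its time. Replacing $M$ by $M+2$ does not affect the claimed estimate. So it suffices to estimate the $\mu_t$-probability that there is no hit.

The vectors with $|v_1v_2|<1/M$ and time in $[0,g[$ fill a region $\mathcal R$ of area $2g/M$. By Siegel's mean value formula, the Haar mean of the number of hits in a block is
\[
\varpi=\frac{6g}{\pi^2M}\ll L^{-\theta}.
\]
We also need to count pairs of hits. Let $v$ be a hit at time $0$, with $|v_1|=|v_2|=\varrho$. Given $v$, the lattice vectors $v'$ with $\det(v,v')=j\ne0$ form a uniformly shifted copy of $\Z v$ on a line. If such a $v'$ is a hit, one of its coordinates is at least $|j|/2\varrho$ and the other is at most $2\varrho/(M|j|)$. The mean number of these hits is thus $O(1/(M|j|))$, and their times exceed $\log j^2$ in absolute value. Summing over $j$, we see that a bounded number of consecutive blocks contains on average $O(\varpi^2)$ pairs of distinct hits.

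Let $B^+(x)$ and $B^-(x)$ be the maxima, over primitive $v\in x$, of
\[
\max\big(0,1-e^g\,\mathrm{dist}(v,\mathcal R)\big)\quad\text{and}\quad\min\big(1,e^g\,\mathrm{dist}(v,\mathcal R^c)\big).
\]
The indicator of a hit in block $0$ lies between $B^-$ and $B^+$. The region $\mathcal R$ has diameter and perimeter $O(e^{g/2})$. So both functions are $e^{3\sqrt L}$-regular, and $\mu(B^+-B^-)\ll e^{-g/2}$.

Let $B$ be either of them. Put $B_i=B\circ a_{ig}$ and $C=\lceil C_0\rceil$. We have shown that
\[
\mu(B)=\varpi+O(\varpi^2),\qquad\mu(B_0B_i)\ll\varpi^2\quad(1\le i\le C).
\]
It remains to estimate $\mu_t\big(\prod_{i\bmod n}(1-B_i)\big)$.

\emph{Generic trajectories.} Let $Q_N=\mu(\prod_{i=1}^N(1-B_i))$, with $Q_N=1$ for $N\le0$. For $N\le n$, Lemma \ref{gap} gives
\[
Q_N-Q_{N+1}=\mu(B)\,Q_{N-C}+O(\varpi^2Q_{N-2C})+O(e^{-\sqrt L}).
\]
Since $n\varpi\ll L^{1/2-\theta}$, induction yields $Q_{N+1}=Q_N(1-\varpi+O(\varpi^2))$.

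\emph{Periodic trajectories.} Let $k=\lfloor L^{1/2-2\theta/3}\rfloor$, and let $e_j$ be the elementary symmetric functions of $B_1,\dots,B_{n-C}$. The Bonferroni inequalities give
\[
\Big|\prod_{i=1}^{n-C}(1-B_i)-\sum_{j<k}(-1)^je_j\Big|\le e_k .
\]
From a set of $k$ indices, choose greedily a subset whose successive distances are at least $C$. It has $j\ge k/C$ elements, and each such subset comes from at most $2^{Cj}$ sets. By Lemma \ref{gap},
\[
\mu(e_k)\le\sum_{j\ge k/C}\frac{(2^{C+1}n\varpi)^j}{j!}+kn^ke^{-\sqrt L}\ll e^{-k}.
\]
Now apply Theorem \ref{mixing}, with $\theta/2$ in place of $\theta$, to each of the $O(n^k)$ monomials. We obtain
\[
\mu_t\Big(\prod_{i=1}^{n-C}(1-B_i)\Big)=Q_{n-C}+O(e^{-k}).
\]
For each omitted index $i_0\in\{1-C,\dots,0\}$, the same argument with one more factor, followed by Lemma \ref{gap}, gives
\[
\mu_t\Big(B_{i_0}\prod_{i=i_0+C}^{i_0+n-C}(1-B_i)\Big)=\mu(B)\,Q_{n-2C+1}+O(e^{-k}).
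\]
Restoring the $C$ omitted factors therefore costs $O(\varpi Q_{n-C}+e^{-k})$. Finally,
\[
\log\mu_t\Big(\prod_{i\bmod n}(1-B_i)\Big)=-n\varpi+O(n\varpi^2+\varpi).
\]
Here $n\varpi=6L/(\pi^2M)\gg1$, $L=2\log t+O(t^{-2})$ and $\varpi\ll\sqrt{\log t}/M$. This is the claimed estimate. \qed

\section{Complements and open problems}

\subsection{Proof of Theorem \ref{uncond}.}
We use two results on zeros.

\begin{known}[\cite{OAI}]\label{qrh}
No Dirichlet $L$-function vanishes in $\Re s>7/8$.
\end{known}

\begin{known}[\cite{HT}]\label{density}
There is an absolute constant $c$ with the following property. Among the normalized cuspidal representations of $\mathrm{GL}_2$ over $\mathbb Q$ of analytic conductor at most $Q$, at most $O_\delta(Q^{c\delta})$ have an $L$-function with a zero in $\Re s\ge1-\delta$, $|\Im s|\le Q$.
\end{known}

Suppose that $t\le N$ and that a character $\psi$ violates $(Z_\delta)$. If $\psi$ factored through the norm, $L(s,\psi)$ would be a product of two Dirichlet $L$-functions. Theorem \ref{qrh} excludes this. So $\psi$ induces a cuspidal representation, of analytic conductor $O(N^5)$. By Theorem \ref{density}, only $O(N^{5c\delta})$ representations arise in this way. Each is induced from at most three quadratic fields. Each field corresponds to $O(\log N)$ values of $t$, because $\epsilon$ is a unit of that field. It suffices to take $5c\delta<\theta'$. \qed

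\subsection{Gaussian behavior for one size.}
Let $f$ be smooth and compactly supported on $X$, with $\mu(f)=0$. Consider the cost $\int_0^Lf(a_sx)\,ds$ of a period, and split the integral at $L-C_0\sqrt L$. By Theorem \ref{mixing}, every fixed moment of either part is the same under $\mu_t$ and under $\mu$, up to $o(1)$. After division by $\sqrt L$, the second part tends to $0$ in mean square, and the moments of the first tend to Gaussian moments \cite{BG}. These smooth costs therefore obey a Gaussian law, possibly degenerate, for each single $t$ that satisfies $(Z_\delta)$. We have not carried out the approximation needed for the digit costs of \cite{CV}.

\subsection{Bounded digits.}
Inclusion--exclusion at level $M$ needs about $k=L/M$ observations, with precision $e^{-k}$. This precision requires a box of at least $k$ steps, which is recorded at $k$ places. The record must have less entropy than $\log h\sim L/2$. Thus $k^2$ must be smaller than $L$, and the exponent $1/2$ is the limit of the method. Any smaller exponent for every $t$, and a fortiori the conjecture of Bourgain and Kontorovich, appears to need another idea.

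\section{Annex: two standard estimates}

\subsection{Proof of Lemma \ref{cusp}.}
If an orbit of $G$ meets $\{\lambda_1<\varrho\}$, its class contains a form $(a,b,c)$ with $0<|a|\le\varrho^2\sqrt D$. The class is determined by $a$ and by $b$ modulo $2a$. The congruence $b^2\equiv D\pmod{4a}$ has $O(\tau(a)s)$ solutions, where $\tau$ is the divisor function and $s^2$ is the largest square dividing $a$. Summing over $a$ gives $O(\varrho^2\sqrt D\,L^4)$ classes. It remains to divide by $h$. \qed

\subsection{Proof of Lemma \ref{gap}.}
After a time shift, the times in $F$ are nonpositive. We also have $F'=F''\circ a_\tau$, where $\tau=C_0\sqrt L$ and the times in $F''$ are nonnegative. Put $Q=Le^{3\sqrt L}$. Then $F$ is $O(Q)$-Lipschitz along the upper triangular group, and $F''$ is $O(Q)$-Lipschitz along the lower one.

Average $F$ over lower unipotent matrices against a smooth bump of width $\varrho$. Average $F''$ over upper unipotent matrices in the same way. By the triangular decomposition near the identity, both averages are $O(Q+1/\varrho)$-regular.

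By invariance of $\mu$, each averaging can be moved to the other factor, where $a_{\pm\tau}$ contracts it. So the correlation changes by $O(Q\varrho+e^{-\tau})$, and the means do not change. By Theorem \ref{ratner}, the covariance of $F$ and $F'$ is
\[
O\big(Q\varrho+e^{-\tau}+(Q+1/\varrho)^2e^{-c\tau}\big).
\]
Take $\varrho=e^{-c\tau/3}$, and then $C_0$ large. \qed

\end{document}
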